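\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\jz}{\langle z\rangle}

\begin{document}
\title{Finite-time collapse of BPS vortex-antivortex pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The moduli space of static vortex-antivortex pairs in the gauged $\PP^1$ sigma model is incomplete in its $L^2$ metric. The geodesic approximation therefore predicts that a vortex and an antivortex, sent towards one another, meet in finite time. This paper proves that the full hyperbolic field equations on $\R^{1+2}$ realise the prediction. From any initial separation, and at every sufficiently small speed, a head-on collision ends in a singularity. The pair shrinks to a point as a lump of degree one, and the blow-up time is asymptotic to the lifetime of the geodesic.

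The collapse is stable under small perturbations which preserve one reflection. With no symmetry at all, it persists after tuning a single real parameter, the aiming angle.

The analysis near the singularity is uniform in the gauge coupling. At zero coupling it gives the same two stability statements for the blow-up of smooth wave maps $\R^{1+2}\to S^2$, outside the equivariant class.
\end{abstract}

\noindent MSC2020: {\tt 35B44; 35L71, 53C80, 70S15}

\section{Introduction}

At critical coupling, the static solitons of a gauged sigma model exert no forces on one another. They fill out a finite-dimensional moduli space, on which the kinetic energy induces a K\"ahler metric $g_{L^2}$. Manton \cite{Man} proposed that slow solitons move along the geodesics of such a metric. Beginning with the work of Stuart \cite{Stu}, this has been justified in several field theories, on time intervals during which the geodesic stays away from any boundary of the moduli space.

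For nonlinear targets, the boundary can be at finite distance. The simplest gauged example is the $\PP^1$ model of Schroers \cite{Sch}. It has two species of soliton, vortices and antivortices, which can be placed anywhere except on top of each other \cite{Yan}. Rom\~ao and Speight \cite{RS} initiated the study of its $L^2$ geometry, with the low-energy dynamics as one of their main motivations. They proved that the space of vortex-antivortex pairs on a round sphere is incomplete. On the plane, pairs with cores at $\pm\eps\in\C\setminus\{0\}$ form a totally geodesic surface with metric $\cF(|\eps|)|\dd\eps|^2$, and they conjectured a formula for $\cF$ with leading term $8\pi\log(1/|\eps|)$. A head-on geodesic of unit speed which starts at $\eps_0>0$ then ends at the finite time
\begin{equation}\label{Tstar}
T_*=\int_0^{\eps_0}\sqrt{\cF(r)}\,\dd r .
\end{equation}
Incompleteness on the plane was subsequently proved by Garc\'\i a Lara \cite{Gar}.

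These are statements about the approximation, and they leave open what the fields do. At any fixed speed the adiabatic estimates fail before the cores meet. The pair radiates as it shrinks, and it might stop or bounce. The same question is raised by the incompleteness of moduli spaces of ungauged lumps \cite{SadSpe}, for which the adiabatic theorem of \cite{Spe} likewise stops short of the boundary.

We answer the question for a pair on the plane. Our main result, Theorem~\ref{main}, says that a BPS pair launched head-on with small speed $v_0$, from any separation, {\em develops a singularity at time $(T_*+o(1))/v_0$}. The fields follow the geodesic almost to its end, and then concentrate nearly all of their energy at one point. This remains true under perturbations of the initial data of size $v_0^2$ in $H^2\times H^1$ which respect the reflection in the line of collision. If the perturbation has no symmetry, collapse still occurs for a suitable aiming angle. One should expect to need this one parameter, since a geodesic with nonzero angular momentum misses the boundary.

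A pair has no rotational symmetry, even up to gauge, and this is the principal difficulty. A narrow pair looks like a wave map into $S^2$, and the blow-up constructions for these, due to Krieger, Schlag and Tataru \cite{KST}, Rodnianski and Sterbenz \cite{RodSte}, and Rapha\"el and Rodnianski \cite{RR}, are equivariant. Krieger, Miao and Schlag \cite{KMS} proved that some of the solutions of the first type survive non-equivariant perturbations. Those solutions have a singularity on the light cone, and the perturbations are supported away from it. For smooth solutions there is numerical evidence of stability beyond equivariance \cite{FP}. Stability is expected to drop to codimension one once the lump can rotate; see \cite[Remark 1.6]{Kim}. Our analysis of narrow pairs, Theorem~\ref{collapse}, includes zero gauge coupling. It shows that smooth wave map blow-up is stable within the class defined by one reflection, and persists with one tuned parameter under general small perturbations (Corollary~\ref{wavemaps}). To our knowledge this is also new.

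Two ideas are taken from \cite{RodSte,RR}. The failure of the Bogomol'ny\u\i\ equations obeys a wave equation with a repulsive potential, and it should be measured by an energy one derivative above the conserved one. In those papers the energy estimate is closed by Morawetz inequalities for radial operators. Here it is closed by compactness and the RAGE theorem, which need neither symmetry nor a refined approximate solution. Lorentz boosts absorb the motion of the centre. The logarithmic divergence of $\cF$ then makes the pair so heavy that, at each scale, its complex separation moves almost along a straight line. The price of this soft approach is that we find the blow-up rate only up to a small error in the exponent. We also do not show that the collapsing data form a hypersurface, and we do not treat compact surfaces or asymmetric potentials.

The paper is arranged as follows. Section~\ref{sec:model} puts the field equations in first order form, in a moving frame, and defines gauge-invariant collective coordinates. Section~\ref{sec:narrow} describes a narrow pair at a fixed time, and Section~\ref{sec:rad} estimates the radiation that it emits. In Section~\ref{sec:collapse} we prove that narrow pairs collapse. Section~\ref{sec:headon} joins this to the geodesic motion at finite separation.

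\section{The Lorentzian gauged $\PP^1$ model}\label{sec:model}

The fields are a map $u:\R^{1+2}\to S^2\subset\R^3$ and a real one-form $A$, with curvature $F=\dd A$. For a coupling constant $e\ge0$, set
$$
{\bf n}=(0,0,e),\qquad k={\bf n}\times u,\qquad m={\bf n}\cdot u,\qquad D_\mu u=\partial_\mu u-A_\mu k,
$$
so that $|k|^2+m^2=e^2$. In signature $(-,+,+)$ the Lagrangian density is
$$
-\tfrac12\left(D^\mu u\cdot D_\mu u+\tfrac12F^{\mu\nu}F_{\mu\nu}+m^2\right).
$$
The planar model of \cite[Section 4]{RS} is the case $e=1$, while $e=0$, $A=0$ gives wave maps. Composing $u$ and the functions $A_\mu$ with a dilation by $\ell$ preserves the energy and replaces $e$ by $\ell e$. We call this {\em rescaling by $\ell$}.

We regard $u^*TS^2$ as a Hermitian line bundle, with $\ii\xi=u\times\xi$ and Hermitian product $\bar\xi\xi'$. Let $\nabla_\mu\xi$ be the tangential part of $\partial_\mu\xi-A_\mu{\bf n}\times\xi$. On functions, $\nabla=\partial$. Direct computation gives
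\begin{equation}\label{ids}
\begin{gathered}
\nabla_\mu k=m\,\ii D_\mu u,\qquad \partial_\mu m=(\ii k)\cdot D_\mu u,\qquad \nabla_\mu D_\nu u-\nabla_\nu D_\mu u=-F_{\mu\nu}k,\\
[\nabla_\mu,\nabla_\nu]=-\ii\,\Omega_{\mu\nu},\qquad \Omega_{\mu\nu}=(\ii D_\mu u)\cdot D_\nu u+mF_{\mu\nu},
\end{gathered}
\end{equation}
and the field equations are
\begin{equation}\label{EL}
\nabla^\mu D_\mu u=m\,\ii k,\qquad \partial^\mu F_{\mu\nu}=-k\cdot D_\nu u .
\end{equation}
Throughout, $\|\cdot\|_p$ is the $L^p$ norm on a time slice, $\|\cdot\|=\|\cdot\|_2$, and $(\cdot,\cdot)$ is the real $L^2$ inner product.

\subsection{States and their evolution}

Fix laboratory coordinates $(t,x)$, with $x=x_1+\ii x_2$. A {\em state} is a smooth set of Cauchy data $(u,A_j;D_0u,F_{0j})$ which satisfies Gauss's law, has $\partial_ju$, $m$, $A_j$, $D_0u$ and $F_{0j}$ in every $H^l(\R^2)$, and carries the topological charge of one pair:
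$$
\int\Omega_{12}=4\pi .
$$
We write $d_l$ for the $H^l\times H^{l-1}$ distance between states. A family of states is continuous if it is so for every $d_l$. A state is {\em symmetric} if it is invariant under $x\mapsto\bar x$ combined with $u_2\mapsto-u_2$ and $A\mapsto-A$. This is a symmetry of (\ref{EL}).

Introduce
\begin{gather*}
\chi=D_0u,\qquad \psi=D_1u+\ii D_2u,\qquad \phi=D_1u-\ii D_2u,\\
E=F_{01}+\ii F_{02},\qquad B=F_{12},\qquad \rho=\ii(B-m),\\
X=(\chi,E),\qquad Y=(\psi,\rho),\qquad G=(X,Y,\phi,m).
\end{gather*}
Thus $X$ is the velocity, $Y=0$ is the system of vortex equations, and $G$ is linearly equivalent to $(D_\mu u,F_{\mu\nu},m)$. The energy density is $\mathcal E=\Omega_{12}+\frac12(|X|^2+|Y|^2)$, so the quantity
$$
v=\left(\|X\|^2+\|Y\|^2\right)^{1/2}
$$
is conserved.

\begin{proposition}\label{LWP}
Every state evolves through states, uniquely up to gauge, on a maximal interval $[0,T)$, and the evolution is continuous in the initial state. If $T<\infty$, then $\sum_\mu\|\nabla_\mu G\|$ is unbounded.
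\end{proposition}

\begin{proof}
In Lorenz gauge, (\ref{EL}) is a semilinear wave system whose nonlinearity is polynomial in $(u,\partial u,A)$, and the constraints propagate. The classical energy method \cite{ShaStr} gives the first assertion. It also continues the solution for as long as $A$, $\partial_\mu A$ and $\partial_\mu u$ are bounded in $H^2$.

In this proof only, let $\nabla$ be the spacetime gradient, and suppose that $\|\nabla G\|$ is bounded. By (\ref{ids}) and (\ref{EL}), $\nabla^\mu\nabla_\mu G$ is a cubic form in $(G,k)$, each term of which contains a factor $G$. Hence
$$
|\nabla^\mu\nabla_\mu\nabla G|\le C(1+|G|^2)(|\nabla G|+|G|),
$$
and the energy inequality gives
$$
\frac{\dd}{\dd t}\|\nabla^2G\|\le C(1+\|G\|_\infty^2)\le C(1+\|\nabla^2G\|).
$$
So on finite intervals the current $k\cdot D_\nu u$ is bounded in $H^2$. The wave equation for $A$ and the identity $\partial_\mu u=D_\mu u+A_\mu k$ now supply the bounds needed to continue.
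\end{proof}

\subsection{First order form in a moving frame}

Let $\nabla_\pm=\nabla_1\pm\ii\nabla_2$, and likewise $\partial_\pm$. In any inertial coordinates, (\ref{ids}), (\ref{EL}) and $\dd F=0$ give
\begin{align*}
\nabla_0\psi&=\nabla_+\chi-kE,& \partial_0\rho&=\partial_-E-\bar k\chi,& \nabla_0\phi&=\nabla_-\chi-k\bar E,\\
\nabla_0\chi&=\nabla_-\psi+k\rho,& \partial_0E&=\partial_+\rho+\bar k\psi,& \nabla_+\phi&=\nabla_0\chi+\ii(B+m)k .
\end{align*}

We shall take components in a moving frame, but keep the laboratory time slices. For $U\in\C$ with $|U|\le\frac12$, let $(y^0,y^1,y^2)$ be the coordinates boosted by velocity $U$, and define $X,Y,\phi,G$ with respect to them. Put
$$
s=y^0+U_1y^1+U_2y^2=t\sqrt{1-|U|^2},\qquad z=y^1+\ii y^2 .
$$
From now on a dot on a field denotes $\nabla_s$ at fixed $z$, the symbols $\nabla,\nabla_\pm,\partial_\pm$ denote derivatives at fixed $s$, and integrals are taken in $z$. The equations become
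\begin{gather}
\dot Y-\Gamma\dot X=\cD X,\qquad \dot X-\Gamma^*\dot Y=-\cD^*Y,\label{dirac}\\
\dot\phi=\nabla_-\chi+\bar U\dot\chi-k\bar E,\qquad \nabla_+\phi=\dot\chi-U\dot\phi+\ii(B+m)k,\label{phieq}
\end{gather}
where
$$
\cD=\begin{pmatrix}\nabla_+&-k\\-\bar k&\partial_-\end{pmatrix},\qquad
\cD^*=-\begin{pmatrix}\nabla_-&k\\ \bar k&\partial_+\end{pmatrix},\qquad
\Gamma=\begin{pmatrix}U&0\\0&\bar U\end{pmatrix}.
$$
For sections of $u^*TS^2$ over a slice we have the Bochner formula
\begin{equation}\label{bochner}
\begin{gathered}
\|\nabla_\mp\xi\|^2=\|\nabla\xi\|^2\pm\int\Omega|\xi|^2,\\
\Omega=\tfrac14|\phi|^2-\tfrac14|\psi|^2+mB+O(|U|)\big(|\chi|(|\phi|+|\psi|)+e|E|\big).
\end{gathered}
\end{equation}
Our measure of radiation is
$$
N=N_U=\left(\|\dot X\|^2+\|\dot Y\|^2\right)^{1/2}.
$$
Laboratory components are marked by a superscript $\circ$ where necessary, and $v$ always has its laboratory value. Since $G-G^\circ$ is a constant linear map of norm $O(|U|)$ applied to $G$, we have $\|X\|+\|Y\|\le Cv$ whenever $|U|\le v\le\frac12$.

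\subsection{Collective coordinates}

We define the {\em width} $\lambda$, {\em velocity} $V\in\C$ and {\em complex rate} $w\in\C$ of a state by the following formulae, all in the laboratory frame:
\begin{equation}\label{coords}
\begin{gathered}
\int|\phi|^4=\frac{256\pi}{3\lambda^2},\qquad \int|\phi|^2\bar\phi\,(D_0u+V_jD_ju)=0,\\
w\int|\phi|^4=-2\int|\phi|^2\bar\phi\,(\nabla_0+V_j\nabla_j)\phi .
\end{gathered}
\end{equation}
Since $V_jD_ju=\frac12(V\phi+\bar V\psi)$, the velocity is well defined whenever $\|\psi\|_4<\|\phi\|_4$. The quantities $v,\lambda,V,w$ and $N_V$ are gauge invariant and $d_2$-continuous. For symmetric states, $w$ is real. Along a solution,
\begin{equation}\label{lamdot}
\frac{\dd\lambda}{\dd t}=\lambda\,{\rm Re}\,w .
\end{equation}
Rescaling by $\ell$ fixes $v$ and $V$, and multiplies $\lambda^{-1},w,N$ and $e$ by $\ell$.

By a {\em lump of width $\ell$} we mean a rotation $Q$ of the inverse stereographic projection of $z/\ell$, with no gauge field. Up to translation these are all the holomorphic maps of degree one. They have $\nabla_+\phi_Q=0$, $|\phi_Q|=4\ell/(\ell^2+|z|^2)$ and $\lambda=\ell$. For a narrow pair with cores at $c\pm\eps$, one should think of $(\lambda,V,w)$ as $(|\eps|,\dot c,\dot\eps/\eps)$.

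\section{The structure of a narrow pair}\label{sec:narrow}

This section concerns a single time slice. We use freely the inequality $\|\xi\|_p\le C\|\xi\|^{2/p}\|\nabla\xi\|^{1-2/p}$ for $2\le p<\infty$, which holds for sections by Kato's inequality. For $v\le1$ it gives $\|mf\|^2\le Ce\|f\|\|\nabla f\|$, and so
\begin{equation}\label{mass}
e\|f\|\le C(\|kf\|+\|\nabla f\|)\qquad\text{for all }f\in H^1 .
\end{equation}

\begin{lemma}\label{apriori}
Let $v$ be smaller than an absolute constant, and let $|U|\le v$, $e\le1$, $N\le1$ and $\lambda\ge\lambda_*$. Then, with $C$ depending only on $\lambda_*$,
\begin{itemize}
\item[\rm(i)] $\|\nabla G\|+\|\dot G\|\le C$;
\item[\rm(ii)] $\|\nabla X\|+\|\dot G\|\le C(N+ev+\|X\|_4)$;
\item[\rm(iii)] $\|\nabla Y\|+\|\phi\psi\|+e\|Y\|\le C(N+v\|X\|_4^2)$.
\end{itemize}
\end{lemma}

\begin{proof}
By (\ref{dirac}), $\|\cD X\|+\|\cD^*Y\|\le CN$. In $\|\cD^*Y\|^2$, the cross terms integrate by parts to $-2\,{\rm Re}\int\bar\psi(\nabla_+k)\rho$, and $\nabla_+k=\ii m(\psi-U\chi)$. Using (\ref{bochner}) and $mB+|k|^2=e^2+O(e|\rho|)$, we obtain
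$$
\|\cD^*Y\|^2=\|\nabla Y\|^2+\tfrac14\|\phi\psi\|^2+e^2\|\psi\|^2+\|k\rho\|^2+\mathcal R,
$$
where
\begin{align*}
|\mathcal R|&\le C\int\left(|\psi|^4+e(|X|+|Y|)|Y|^2+|U||\chi|(|\phi|+|\psi|)|\psi|^2\right)\\
&\le\tfrac18\|\phi\psi\|^2+C\left(v^2\|\nabla Y\|+ve\|Y\|+v^3\|X\|_4^2\right)\|\nabla Y\| .
\end{align*}
Together with (\ref{mass}) for $f=\rho$, this proves (iii).

Next, $\|\nabla_+\chi\|+\|\partial_-E\|\le C(N+ev)$ and $|\Omega|\le C|G|^2$. So (\ref{bochner}) and (\ref{phieq}) give
$$
\|\nabla X\|+\|\dot G\|\le C(N+ev+\|G\|_4\|X\|_4),\qquad \|\nabla G\|\le C(N+e+\|G\|_4^2),
$$
with absolute constants. Finally,
$$
\|G\|_4^2\le C\left(\|\phi^\circ\|_4^2+\|m\|_4^2+\|(X^\circ,Y^\circ)\|_4^2\right)\le C(\lambda^{-1}+e+v\|\nabla G\|).
$$
For small $v$ the last term can be absorbed, and (i) and (ii) follow.
\end{proof}

We say that a state is {\em $(\delta,b)$-controlled} in the frame $U$ if
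\begin{equation}\label{controlled}
\tfrac14\le\lambda\le4,\qquad 0<b\le v\le\delta,\qquad |U|\le v,\qquad v(N+ev)\le\delta b^2 .
\end{equation}
Note that this implies $e\le\delta$ and $N+ev\le\delta b$. A {\em controlled sequence} is a sequence of such states with $\delta\to0$, along which $b$, $e$ and $U$ may all vary. We suppress its index. Estimates for controlled sequences are asserted for large index, with constants $C$ that do not depend on the sequence.

\begin{lemma}\label{lump}
Every controlled sequence has a subsequence along which, after translations and gauge transformations, $\lambda\to\ell$, $eA\to0$ in $H^1_{\rm loc}$, and $u$ converges weakly in $H^2_{\rm loc}$ to a lump $Q$ of width $\ell$. Moreover $|\phi|\to|\phi_Q|$ and $X,Y,m\to0$ in $L^p$ for $2\le p<\infty$.
\end{lemma}

\begin{proof}
The function $|\phi|$ is bounded in $H^1$ and bounded below in $L^4$. Summing the local form of $\|f\|_4^4\le C\|f\|^2\|f\|_{H^1}^2$ over unit discs, we find one disc on which its $L^2$ norm is bounded below. Translate this disc to the origin.

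In Coulomb gauge on a disc of radius $R\ge1$ we have $\|A\|_{H^1}\le CR$. Letting $R\to\infty$ slowly gives $eA\to0$, and then Lemma~\ref{apriori} bounds $u$ in $H^2_{\rm loc}$. A weak limit $Q$ is nonconstant and holomorphic. Since $\frac14\|\phi\|^2+\|m\|^2\to4\pi$, its energy is at most $4\pi$. It therefore has degree one and takes up all the energy. This gives the convergence in $L^2$, and interpolation does the rest. A further bounded translation centres $Q$.
\end{proof}

In particular $V$ and $w$ are defined. We call the origin of the translated coordinate a {\em centre} of the state. The next two lemmas refer to such a subsequence, and we put
$$
\beta=b+\|X\|_4,\quad \cN=N+b^2,\quad M=\cN+ev,\quad L=v/M,\quad \jz=(1+|z|^2)^{1/2}.
$$
By (\ref{controlled}),
\begin{equation}\label{ML}
eL\le1,\qquad M^2L=vM\le2\delta b^2 .
\end{equation}
The velocity splits into a part attached to the lump and a part spread over the long length $L$.

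\begin{lemma}\label{split}
We have $|X|\le f_1+f_2$, where $\|\jz^{1/2}f_1\|_8\le C\beta$ and $\|f_2\|_p\le CML^{2/p}$ for $4\le p\le8$.
\end{lemma}

\begin{proof}
The map $\chi\mapsto\hat\chi=\chi-\sqrt{-1}\,u\times\chi$ embeds $u^*TS^2$ complex linearly in the trivial bundle $\C^3$. In any gauge,
$$
|\partial_+\hat\chi|\le C\big(|\nabla_+\chi|+(|G|+e|A|)|\chi|\big).
$$
Cover the plane, with bounded overlap, by discs of radius $2L$, so that each disc of radius $L$ lies in one of them. On each disc choose the Coulomb potential $A^{(j)}$, whose $L^2$ norm is at most $CL$ times that of $F$ on the disc, and extend it by zero. Set
$$
\varpi=|G|+e\sum_j|A^{(j)}|,\qquad g=|\cD X|+(e+L^{-1})|X| .
$$
Then $\|g\|\le CM$. Apply the Cauchy--Pompeiu formula to $\hat\chi$ and $\bar E$, cut off at distance $L$ from a given point. This yields the pointwise inequality
$$
|X|\le C\,I*(g+\varpi|X|),\qquad I(z)=|z|^{-1}{\bf 1}_{|z|<L}.
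$$

Write $\varpi=\varpi_{\rm in}+\varpi_{\rm out}$, with $\varpi_{\rm in}=|G|{\bf 1}_{|z|<R_0}$. By Lemma~\ref{lump}, $\|F\|\to0$, and $\|\varpi_{\rm out}\|$ is as small as we please if the absolute constant $R_0$ is large. The Stein--Weiss inequality \cite{SteWei} states that
$$
\big\||z|^a(|z|^{-1}*f)\big\|_p\le C\big\||z|^af\big\|_q,\qquad \tfrac1q=\tfrac1p+\tfrac12,\quad 2<p<\infty,\quad 0\le a<1-\tfrac2p .
$$
By H\"older's inequality we may therefore fix $R_0$ so that the positive operator ${\sf T}f=CI*(\varpi_{\rm out}f)$ has norm at most $\frac12$ on $L^p$ for $4\le p\le8$, and for the norm $\|\jz^{1/2}f\|_8$. Iteration gives $|X|\le f_1+f_2$, with
$$
f_1=C\sum_{n\ge0}{\sf T}^n\big(I*(\varpi_{\rm in}|X|)\big),\qquad f_2=C\sum_{n\ge0}{\sf T}^n(I*g).
$$
Now $I*(\varpi_{\rm in}|X|)\le C\jz^{-1}\|G\|_{12}\|X\|_4\le C\beta\jz^{-1}$, while Young's inequality gives $\|I*g\|_p\le CL^{2/p}\|g\|$.
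\end{proof}

\begin{lemma}\label{modes}
Along a further subsequence, $\chi/\beta$ converges weakly in $H^1_{\rm loc}$ to $\chi_\infty=-\frac12(p_0+p_1z)\phi_Q$ for some $p_0,p_1\in\C$, and
$$
\|X\|_4/\beta\to\|\chi_\infty\|_4,\qquad (V-U)/\beta\to p_0,\qquad w/\beta\to p_1 .
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{apriori}(ii), $X/\beta$ has a weak limit $(\chi_\infty,E_\infty)\in L^4$. As $N+ev=o(\beta)$, it satisfies $\nabla_+\chi_\infty=0$ and $\partial_-E_\infty=0$. Thus $E_\infty=0$ and $\chi_\infty/\phi_Q$ is entire, and the $L^4$ bound forces this function to be affine. Lemma~\ref{split} and (\ref{ML}) bound the $L^4$ norm of $X$ on $|z|>R$ by $C\beta R^{-1/4}+o(b)$. This gives the first limit.

The laboratory derivative $\partial_t+U_j\partial_{x_j}$ equals $(1+o(1))\partial_s$, and $\phi^\circ-\phi=O(v)G$. The equation defining $V$ therefore gives
$$
\tfrac12\lim\frac{V-U}{\beta}\int|\phi_Q|^4=-\int|\phi_Q|^2\bar\phi_Q\chi_\infty=\tfrac12p_0\int|\phi_Q|^4 .
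$$
By (\ref{phieq}), the derivative of $\phi^\circ$ which occurs in the definition of $w$, divided by $\beta$, is bounded in $L^2$ and converges weakly to
$$
\nabla_-\chi_\infty+\tfrac12p_0\nabla_-\phi_Q=-\tfrac12p_1\nabla_-(z\phi_Q).
$$
The last limit follows, because $\int|\phi_Q|^2\bar\phi_Q\nabla_-(z\phi_Q)=\int(2+\frac12z\partial_-)|\phi_Q|^4=\int|\phi_Q|^4$.
\end{proof}

\begin{corollary}\label{frame}
There are absolute constants $\delta_0,C>0$ such that a $(\delta_0,b)$-controlled state with
\begin{equation}\label{slow}
|V-U|+|w|\le4b
\end{equation}
satisfies
\begin{gather}
\|X\|_4+\|\nabla X\|+\|\dot G\|\le Cb,\qquad \|\nabla Y\|+\|\phi\psi\|+e\|Y\|\le C\cN,\label{XY}\\
N_V\le(1+Cv)N_U+Cb|V-U| .\label{reboost}
\end{gather}
\end{corollary}

\begin{proof}
Along controlled sequences, Lemma~\ref{modes} gives $\|X\|_4\le C(|V-U|+|w|)+o(\beta)$. So $\|X\|_4\le Cb$ for small $\delta_0$, and Lemma~\ref{apriori} gives (\ref{XY}).

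The frames $U$ and $V$ differ by a Lorentz transformation $1+O(d)$, where $d=|V-U|\le4b$. On passing from one to the other, $(\dot X,\dot Y)$ changes by at most
$$
Cd\,(|\dot G|+|\nabla X|+|\nabla Y|)+Cd^2|\nabla G|,
$$
and the measure changes by a factor $1+O(v)$. This proves (\ref{reboost}).
\end{proof}

\section{Control of the radiation}\label{sec:rad}

A pair of unit width which shrinks at rate $b$ changes appreciably in a time of order $1/b$. In this section we prove that little radiation accumulates in that time.

\begin{proposition}\label{radiation}
There are absolute constants $\delta_1\in(0,\delta_0]$ and $C_1\ge1$ with the following property. Suppose that a solution is $(\delta_1,b)$-controlled in a fixed frame $U$, and satisfies (\ref{slow}), for $0\le s\le s_1\le2/b$. Then on this interval
$$
N(s)\le\tfrac54N(0)+C_1b^2 .
$$
\end{proposition}

It is essential that the factor $\frac54$ is close to $1$. Gr\"onwall's inequality alone would give a large constant in its place.

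Differentiating (\ref{dirac}) in $s$, one finds that
$$
\cH=\tfrac12N^2-(\Gamma\dot X,\dot Y)-(Y,\dot\cD X)\qquad\text{satisfies}\qquad \dot\cH=-(Y,\ddot\cD X)-2(Y,\dot\cD\dot X).
$$
Here $\dot\cD=[\nabla_s,\cD]$ is a multiplication operator. By (\ref{ids}), its diagonal entries are $-\ii(\Omega_{01}+\ii\Omega_{02})$ and $0$, and its off-diagonal entries are $-\ii m\chi$ and the conjugate of this. Hence, with $P=|\psi||G|+e|Y|$,
\begin{equation}\label{Hraw}
\begin{gathered}
|\cH-\tfrac12N^2|\le|U|N^2+C\int P|X|^2,\\
|\dot\cH|\le C\int\left(P|X||\dot X|+|\psi||X|^2|\dot G|+e|Y||X|^3\right).
\end{gathered}
\end{equation}
Compactify the $z$-plane stereographically to $S^2$, and let $\|\psi\|_*=\|\jz^{-1/2}\psi\|_8$. Up to a constant, this is the norm of $|\psi|$ in $L^8(S^2)$.

\begin{lemma}\label{energy}
Along a centred controlled sequence satisfying (\ref{slow}),
\begin{gather}
\big\||\psi|\big\|_{H^1(S^2)}\le C\cN,\qquad e\|Y\|_4=o(\cN),\label{psiS2}\\
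|\cH-\tfrac12N^2|\le vN^2+Cb^2\cN,\qquad |\dot\cH|\le Cb\,\cN\left(\|\psi\|_*+b^2+o(\cN)\right).\label{Hest}
\end{gather}
\end{lemma}

\begin{proof}
By Lemma~\ref{lump}, $|\phi|$ is bounded below on a subset of the unit disc of area at least $1$. The first bound follows from (\ref{XY}), the conformal invariance of the Dirichlet integral and Poincar\'e's inequality on $S^2$. Also $e\|Y\|_4\le Ce^{1/2}\cN$.

Since $L^{-1}=\cN/v+e$, we have $\|Y\|\le C\cN L$, and so $\|Y\|_p\le C\cN L^{2/p}$. Lemma~\ref{split} and (\ref{ML}) now give
\begin{align*}
\big\|\psi|X|^2\big\|&\le2\|\jz^{-1}\psi\|_4\|\jz^{1/2}f_1\|_8^2+2\|Y\|_6\|f_2\|_6^2\le C\cN(b^2+M^2L)\le C\cN b^2,\\
\|PX\|&\le\|G\|_4\left(\|\psi\|_*\|\jz^{1/2}f_1\|_8+\|Y\|_8\|f_2\|_8\right)+e\|Y\|_4\|X\|_4\\
&\le Cb\|\psi\|_*+o(b\cN).
\end{align*}
Further, $e\int|Y||X|^2\le C\cN b^2$ and $e\int|Y||X|^3\le C\cN b^3$. Insert these bounds and $\|\dot G\|\le Cb$ in (\ref{Hraw}).
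\end{proof}

The gain comes from the following lemma, which says that waves do not linger near a lump.

\begin{lemma}\label{RAGE}
There is a function $\varrho(S)$, tending to $0$ as $S\to\infty$, with the following property. Let $Q$ be a lump of width in $[\frac14,4]$, and let $\xi(s)$, $0\le s\le S$, be sections of $Q^*TS^2$ which solve $\ddot\xi=\nabla_+\nabla_-\xi$ weakly, with $\|\dot\xi\|+\|\nabla\xi\|+\|\phi_Q\xi\|\le1$. Then
$$
\frac1S\int_0^S\|\xi\|_*\,\dd s\le\varrho(S).
$$
\end{lemma}

\begin{proof}
By scaling we may take the width to be $1$. The operator $H=-\nabla_+\nabla_-=\nabla^*\nabla+\frac14|\phi_Q|^2$ is nonnegative and injective on $L^2$. On the $n$th angular mode it is
$$
-\partial_r^2-\frac1r\partial_r+\frac1{r^2}\left(n-\frac{2r^2}{1+r^2}\right)^2+\frac4{(1+r^2)^2}.
$$
The potential is $O(r^{-2})$ at infinity. So a nonzero solution with eigenvalue $\omega^2>0$ is asymptotic to a nonzero combination of $r^{-1/2}\ee^{\pm\ii\omega r}$, and is not in $L^2$. Thus $H$ has no eigenvectors.

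The map $Q$ identifies the space with squared norm $\|\nabla\xi\|^2+\frac14\|\phi_Q\xi\|^2$ with $H^1(S^2;TS^2)$. In this space, sections which vanish near a given point are dense. Hence $(\xi,\dot\xi)$ is an orbit of the unitary wave group ${\sf U}(s)$ on $H^1(S^2;TS^2)\oplus L^2$, whose generator has purely continuous spectrum.

The RAGE theorem \cite[Theorem XI.115]{ReeSim} states that, for such a group and a compact operator ${\sf K}$, the mean of $\|{\sf KU}(s)y\|^2$ over $[0,S]$ tends to zero uniformly for $\|y\|\le1$. It applies to ${\sf K}(\xi,\dot\xi)=\xi\in L^8(S^2)$, which by Rellich's theorem is a norm limit of operators of finite rank.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{radiation}]
Suppose that it fails. Then there is a sequence of solutions satisfying the hypotheses, with $\delta\to0$, for which $\bar N=\max N$ obeys
$$
N(0)\le\tfrac45\bar N,\qquad b^2=o(\bar N).
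$$
Any choice of times gives a controlled sequence, so Lemma~\ref{energy} holds uniformly in $s$, with $\|\cdot\|_*$ taken about a centre at time $s$.

Fix $S$, and choose for each solution any window of length $S$ in $[0,s_1]$. Apply Lemma~\ref{lump} on its initial slice, and extend the gauge by $A_s=0$. Then $\partial_su=\chi\to0$ in $L^2$ and $\partial_sA\to0$ in $H^1$. So, uniformly on the window, $eA\to0$ in $H^1_{\rm loc}$ and $u\to Q$ in $W^{1,4}_{\rm loc}$, and the same centre serves throughout.

By (\ref{XY}) and (\ref{psiS2}), a subsequence of $\psi/\bar N$ converges in $C^0([0,S];L^2_{\rm loc})$ to a section $\xi$ with $\|\dot\xi\|+\|\nabla\xi\|+\|\phi_Q\xi\|\le C$. From (\ref{dirac}),
$$
\nabla_s(\dot\psi-U\dot\chi)=\nabla_+\dot\chi-k\dot E+(\dot\cD X)_1,\qquad \dot\chi=\nabla_-\psi+\bar U\dot\psi+k\rho .
$$
The terms $U\dot\chi$, $\bar U\dot\psi$ and $k\dot E$ are $o(\bar N)$ in $L^2$. The term $k\rho$ is $o(\bar N)$ in $L^4$, and $\dot\cD X$ is $O(b^2)$ in $L^1_{\rm loc}$. Hence $\ddot\xi=\nabla_+\nabla_-\xi$. By (\ref{psiS2}) and Rellich's theorem, $\|\psi\|_*/\bar N\to\|\xi\|_*$ boundedly at each time. Lemma~\ref{RAGE} now shows that
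$$
\int\|\psi\|_*\,\dd s\le\big(C\varrho(S)+o(1)\big)S\bar N
$$
on the window. As the windows were arbitrary, this holds uniformly on all of them.

The interval $[0,s_1]$ consists of at most $2/(bS)$ windows and a remainder of length less than $S$. Since $b\to0$, (\ref{Hest}) gives
$$
\tfrac12\bar N^2-\tfrac12N(0)^2\le\int_0^{s_1}|\dot\cH|\,\dd s+o(\bar N^2)\le\big(C\varrho(S)+o(1)\big)\bar N^2 .
$$
For large $S$ this contradicts $N(0)\le\frac45\bar N$.
\end{proof}

\section{Collapse at small separation}\label{sec:collapse}

Let $\kappa=20C_1$. We call a state {\em $\delta$-narrow} if $\|\psi^\circ\|_4<\|\phi^\circ\|_4$ and
\begin{equation}\label{narrow}
\max\{|V|,\lambda|w|\}<v<\delta,\qquad ev^2<\delta\lambda|w|^2,\qquad N_V<\kappa\lambda|w|^2 .
\end{equation}
These conditions are $d_2$-open and invariant under rescaling. They imply $w\ne0$, and we call $\theta=\arg(-w)$ the {\em angle} of the state.

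Let $0<\alpha<1$. We say that a solution with maximal time $T$ {\em collapses with accuracy $\alpha$} from time $t_0$ if $T<\infty$ and, for $t_0\le t<T$,
\begin{equation}\label{accuracy}
|(T-t)w(t)+1|\le\alpha,\qquad \left\|\mathcal E(t)-\frac{4\lambda(t)^2}{(\lambda(t)^2+|x-c(t)|^2)^2}\right\|_1\le\alpha,
\end{equation}
where $c(t)$ converges as $t\to T$. By (\ref{lamdot}), $\lambda$ then lies between constant multiples of $(T-t)^{1+\alpha}$ and $(T-t)^{1-\alpha}$. So $\|Du\|_\infty\to\infty$, and energy at least $4\pi-\alpha$ concentrates at a single point. In this section we prove

\begin{theorem}\label{collapse}
For each $\alpha\in(0,1)$ the following holds for all sufficiently small $\delta$ and all $e\ge0$.
\begin{itemize}
\item[\rm(i)] Every symmetric $\delta$-narrow state with $\theta=0$ collapses with accuracy $\alpha$.
\item[\rm(ii)] Consider a continuous path of $\delta$-narrow states with $|\theta|\le\frac\pi4$, whose ends have angles $-\frac\pi4$ and $\frac\pi4$. It contains a state which collapses with accuracy $\alpha$.
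\end{itemize}
\end{theorem}

\subsection{Motion across one scale}

\begin{proposition}\label{step}
For each $\alpha>0$ the following holds for all sufficiently small $\delta$. A $\delta$-narrow state with $|\theta|\le\frac\pi4$, width $\lambda_0$ and rate $w_0$ evolves up to time $t_1=1/(2|w_0|)$, and the state at $t_1$ is again $\delta$-narrow. On $[0,t_1]$,
\begin{equation}\label{line}
\left|\frac{w_0}{w(t)}-(1+w_0t)\right|+\left|\frac{\lambda(t)}{\lambda_0}-|1+w_0t|\right|\le\alpha,
\end{equation}
and the second inequality of (\ref{accuracy}) holds with $|c(t)-c(0)|\le vt+C\lambda_0$.
\end{proposition}

\begin{proof}
It suffices to show that, for any sequence of such states with $\delta\to0$, the conclusions hold for large index. Rescale so that $\lambda_0=1$, put $b=|w_0|$, and fix the frame $U=V(0)$. Consider the largest initial subinterval of $[0,t_1]$ on which the solution exists and
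\begin{equation}\label{boot}
\tfrac14\le\lambda\le4,\qquad |V-U|+|w|\le4b,\qquad N_U\le2\kappa b^2 .
\end{equation}
There the solution is $((2\kappa+1)\delta,b)$-controlled. By Lemma~\ref{apriori} and Proposition~\ref{LWP}, it continues past the end of this subinterval. Proposition~\ref{radiation} gives
\begin{equation}\label{Nimproved}
N_U\le(\tfrac54\kappa+C_1)b^2=1.3\,\kappa b^2 .
\end{equation}
All estimates below are uniform on the subinterval.

Let $z_0(s)$ be a centre, with $z_0(0)=0$, and set
$$
\Phi=\frac{4\lambda}{\lambda^2+|z-z_0|^2},\qquad W=V-U+w(z-z_0).
$$
By Lemmas~\ref{lump} and~\ref{modes}, $|\phi|-\Phi\to0$ in $L^2$, and in $L^1_{\rm loc}$ we have
\begin{equation}\label{model}
\chi\bar\phi=-\tfrac12W\Phi^2+o(b),\qquad |\chi|^2=\tfrac14|W|^2\Phi^2+o(b^2).
\end{equation}
Since $\|\dot\phi\|\le Cb$, the centre moves by at most $1$ during a small fixed multiple of the time $1/b$. So $|z_0|\le C$. This proves the assertions about $\mathcal E$ and $c$.

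By (\ref{dirac}), (\ref{phieq}) and (\ref{psiS2}), in $L^2_{\rm loc}$ we have
$$
\dot\chi=\nabla_-\psi+o(b^2),\qquad \dot\phi=\nabla_-\chi+o(b),\qquad \nabla_+\chi=o(b),\qquad \nabla_+\phi=o(1),
$$
and also $\psi=O(b^2)$ and $\chi=O(b)$. For a fixed test function $\varphi$, integration by parts therefore gives
\begin{equation}\label{virial}
\frac{\dd}{\dd s}\int\chi\bar\phi\,\varphi=-\int\psi\bar\phi\,\partial_-\varphi-\int|\chi|^2\partial_+\varphi+o(b^2).
\end{equation}
Let $\vartheta$ be a radial cutoff, equal to $1$ for $|z|\le1$ and to $0$ for $|z|\ge2$, and let $R$ be large. The means of $|\psi|$ over two circles of radii $r<r'$ differ by at most $C\|\nabla\psi\|\sqrt{\log(r'/r)}$. So the mean of $|\psi|$ over $R<|z|<2R$ is at most $Cb^2\sqrt{\log R}$, and
\begin{equation}\label{annulus}
\int_{R<|z|<2R}|\psi||\phi|\le Cb^2\sqrt{\log R}+o(b^2).
\end{equation}

First take $\varphi=\vartheta(z/R)$. Then $\int W\Phi^2\varphi=16\pi(V-U)+O(b/R)$, and the right side of (\ref{virial}) is $O(b^2R^{-1}\sqrt{\log R})+o(b^2)$. Integrate in $s$, pass to the limit along the sequence, and then let $R\to\infty$. This gives
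\begin{equation}\label{Vconst}
V-U=o(b).
\end{equation}
Next take $\varphi=\bar z\,\vartheta(z/R)$. Now $\partial_-\varphi$ is bounded and supported in the annulus, while
$$
\tfrac12\int W\Phi^2\varphi=16\pi\lambda^2w\log R+O(b),\qquad \tfrac14\int|W|^2\Phi^2\partial_+\varphi=16\pi\lambda^2|w|^2\log R+O(b^2).
$$
These terms dominate (\ref{annulus}). Dividing by $\log R$ and taking limits in the same order, we obtain
$$
\lambda^2w(t)=w_0+\int_0^t\lambda^2|w|^2\,\dd t'+o(b).
$$
Without the error term, the solution of this equation and (\ref{lamdot}) is $\lambda=|1+w_0t|$, $w=w_0/(1+w_0t)$. Gr\"onwall's inequality in the variable $bt$ gives (\ref{line}) with $o(1)$ on the right. Together with (\ref{Nimproved}) and (\ref{Vconst}), this strictly improves (\ref{boot}). So the subinterval is all of $[0,t_1]$.

It remains to check (\ref{narrow}) at $t_1$. Since $|1-\frac12\ee^{\ii\theta}|\le0.737$ for $|\theta|\le\frac\pi4$, we have $\lambda|w|^2\ge1.35\,b^2$ there. The second condition thus persists. The third follows from (\ref{Nimproved}), (\ref{Vconst}) and (\ref{reboost}). For the first, (\ref{coords}) gives
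$$
|V|\le(2+o(1))\frac{\|\Phi\|_6^3}{\|\Phi\|_4^4}\,v=\left(\frac3{2\sqrt{5\pi}}+o(1)\right)v<v .
$$
Finally, $\|\chi\|\le Cv$, whereas by (\ref{model}) the local limits of $|\chi|/b$ are nonzero multiples of $|z-z_0|\Phi$, which is not in $L^2$. So $b=o(v)$, and $\lambda|w|<v$.
\end{proof}

\subsection{Proof of Theorem~\ref{collapse}}

Apply Proposition~\ref{step} with tolerance $\alpha'=\alpha/100$. Set $t_0=0$ and $t_{j+1}=t_j+1/(2|w(t_j)|)$. For as long as the angles $\theta_j$ at these times satisfy $|\theta_j|\le\frac\pi4$, the next state exists and is $\delta$-narrow, and
$$
\left|\theta_{j+1}-\theta_j+\arg(1-\tfrac12\ee^{\ii\theta_j})\right|\le3\alpha' .
$$
In particular $|\theta_{j+1}|<\frac\pi2$, and $\theta_j=\pm\frac\pi4$ implies $\pm\theta_{j+1}>\frac\pi4$.

In case (i), $w$ remains real, so $\theta_j=0$ for all $j$. In case (ii) we use a topological shooting argument, of a kind that is standard in soliton constructions (see for instance \cite{CMM}). Suppose that $I_j$ is a compact interval of path parameters on which $|\theta_0|,\dots,|\theta_j|\le\frac\pi4$, with $\theta_j=-\frac\pi4$ and $\theta_j=\frac\pi4$ at its two ends. Then $\theta_{j+1}$ is continuous on $I_j$ and overshoots at both ends. So there is an interval $I_{j+1}\subset I_j$ of the same kind. A point of $\bigcap I_j$ has $|\theta_j|\le\frac\pi4$ for all $j$.

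In either case, let $\zeta=1/w$. By (\ref{line}), both $|\zeta(t_j)|$ and $\lambda(t_j)$ are multiplied by at most $\frac34$ at each step. So $T=\lim t_j$ is finite and $\lambda\to0$, which shows that $T$ is the maximal time. Summing (\ref{line}) over the remaining steps gives, for $t_j\le t\le t_{j+1}$,
$$
|\zeta(t)+T-t|\le5\alpha'|\zeta(t_j)|\le11\alpha'|\zeta(t)| .
$$
This is the first inequality of (\ref{accuracy}). The second is part of Proposition~\ref{step}, and the displacements of $c$ are summable. \qed

\subsection{The ungauged model}

For $e=0$ and $A=0$, the states are smooth wave map data of degree one. Let $Q$ be a lump of unit width, and let $\xi_b=\frac12b\,x\,\vartheta(b^2x)\phi_Q$.

\begin{corollary}\label{wavemaps}
Let $\alpha\in(0,1)$. For all sufficiently small $b>0$ there is $r>0$ such that the following holds for wave maps $\R^{1+2}\to S^2$.
\begin{itemize}
\item[\rm(i)] If $Q$ is symmetric, every symmetric state within distance $r$ of $(Q,\xi_b)$ in $H^2\times H^1$ collapses with accuracy $\alpha$.
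\item[\rm(ii)] Every continuous family of states which is uniformly within distance $r$ of the family $(Q,\ee^{\ii a}\xi_b)$, $|a|\le\frac\pi3$, contains a state which collapses with accuracy $\alpha$.
\end{itemize}
\end{corollary}

\begin{proof}
As $b\to0$, the state $(Q,\ee^{\ii a}\xi_b)$ has $\lambda=1$, $V=0$, $w\sim-b\ee^{\ii a}$, $v^2\sim16\pi b^2\log(1/b)$ and $N=\|\nabla_+\xi_b\|=O(b^3)$. It is therefore $\delta$-narrow for small $b$, and this condition is open. Apply Theorem~\ref{collapse}, to a subpath in case (ii).
\end{proof}

\section{Head-on collisions}\label{sec:headon}

From now on $e=1$. We recall the description of the static pairs; see \cite[Chapter 11]{Yan}, \cite[Sections 3 and 4]{RS} and \cite{Gar}. For distinct $z_\pm\in\C$ there is a unique gauge class of solutions of $Y=0$ with a vortex at $z_+$ and an antivortex at $z_-$. It depends smoothly on $z_\pm$, and $u_3=-\tanh(h/2)$, where $h$ is the unique solution of
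$$
\Delta h=2\tanh(h/2)+4\pi(\delta_{z_+}-\delta_{z_-})
$$
which vanishes at infinity. The decay is exponential. A tangent vector $(\dot z_+,\dot z_-)$ is represented by the decaying solution $X$ of $\cD X=0$ given by
\begin{equation}\label{tangent}
\chi=-\ii\eta k,\qquad E=-\ii\partial_+\eta,\qquad \Delta\eta=|k|^2\eta\quad\text{away from }z_\pm,
\end{equation}
where $\eta\pm\dot z_\pm/(x-z_\pm)$ is smooth near $z_\pm$. Its length in $g_{L^2}$ is $\|X\|$.

Fix $\eps_0>0$. In the surface of centred pairs $z_\pm=\pm\eps$, let $\eps_a(\sigma)$ be the geodesic of unit speed which leaves $\eps_0$ in the direction $-\ee^{\ii a}$. We write $\eps_{\rm rad}$ for the head-on geodesic, $a=0$. Let $\cS(v_0,a)$ be the state consisting of the static pair at $\pm\eps_0$ and the velocity (\ref{tangent}) that represents $v_0\eps_a'(0)$. We use a gauge in which the static pair is symmetric and tends exponentially to $u=(1,0,0)$, $A=0$. Then $\cS(v_0,0)$ is symmetric. With $T_*$ as in (\ref{Tstar}), our main result is

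\begin{theorem}\label{main}
Let $\eps_0>0$ and $\alpha\in(0,1)$. The following holds for all sufficiently small $v_0>0$. Let $\cS_a$, $|a|\le\alpha$, be any continuous family of states with $d_2(\cS_a,\cS(v_0,a))\le v_0^2$. Then, for at least one $a$, the solution with data $\cS_a$ has these properties:
\begin{itemize}
\item[\rm(i)] its maximal time $T$ is finite, and $|v_0T-T_*|\le\alpha$;
\item[\rm(ii)] for $0\le v_0t\le T_*-\alpha$, its component $u_3$ is uniformly within $\alpha$ of that of the static pair $\eps_{\rm rad}(v_0t)$;
\item[\rm(iii)] it collapses with accuracy $\alpha$ from some time on.
\end{itemize}
Every symmetric state within $d_2$-distance $v_0^2$ of $\cS(v_0,0)$ has properties {\rm(i)--(iii)}. For $\cS(v_0,0)$ itself and all $t$ close to $T$, the map $u(t)$ takes both values $(0,0,\pm1)$ within distance $2\lambda(t)$ of the origin.
\end{theorem}

\subsection{Asymptotic geometry at small separation}

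The next lemma includes the leading term of the formula for $\cF$ conjectured in \cite{RS}.

\begin{lemma}\label{small}
For the static pair at $\pm\eps$ with the velocity representing $\dot\eps\ne0$, we have, uniformly in $\dot\eps$ as $\eps\to0$,
$$
\cF(|\eps|)=8\pi\log\frac1{|\eps|}+O(1),\qquad \lambda\sim|\eps|,\qquad V=o(|\dot\eps|),\qquad w\sim\dot\eps/\eps .
$$
\end{lemma}

\begin{proof}
We may assume that $\eps>0$. With $K_0,K_1$ the modified Bessel functions, let
$$
h_0=\log\left|\frac{x-\eps}{x+\eps}\right|^2,\qquad h_1=2K_0(|x+\eps|)-2K_0(|x-\eps|).
$$
These functions and $h$ are odd in $x_1$, vanish at infinity and have the same singularities. On $x_1>0$ the maximum principle gives $h\le0$. There we then have $\Delta(h-h_0)\le0$ and $(\Delta-1)(h-h_1)=2\tanh(h/2)-h\ge0$, so $h_0\le h\le h_1\le0$. Since $K_0(|x|)+\log|x|$ is Lipschitz, $|h-h_0|\le C\eps$. Hence
\begin{equation}\label{ku3}
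|k|^2=(1+O(\eps))\frac{|x^2-\eps^2|^2}{(|x|^2+\eps^2)^2},\qquad u_3^2\le\frac{4\eps^2}{|x|^2+\eps^2}.
\end{equation}
In the variable $z=x/\eps$, the Laplacian of $h-h_0$ is $O(\eps^2)$, so its gradient is $O(\eps)$. In the gauge where $u$ has stereographic coordinate $\ee^{(h-h_0)/2}(z-1)/(z+1)$, it converges to the lump $Q=(z-1)/(z+1)$, of width $1$. As $|\phi|=|k||\nabla h|$, the rescaled $|\phi|$ converges uniformly to $|\phi_Q|$. It is bounded in $L^2$, so it converges in $L^4$, and $\lambda\sim\eps$.

Now let $|\dot\eps|=1$, and compare $\eta$ with
$$
\eta_1=-\dot\eps\sum_\pm K_1(|x\pm\eps|)\frac{|x\pm\eps|}{x\pm\eps},
$$
which has the same poles and satisfies $\Delta\eta_1=\eta_1$ elsewhere. The difference $f=\eta-\eta_1$ is in $H^1$ and solves $(-\Delta+|k|^2)f=u_3^2\eta_1$. By (\ref{ku3}), the right side is $O(\eps^{1/2})$ in $L^{4/3}$. So $\|f\|_{H^1}\le C\eps^{1/2}$, by (\ref{mass}). Since $|\partial_+\eta_1|\le\sum_\pm K_0(|x\pm\eps|)$, we get $\|E\|\le C$. On the unit disc $\eta_1=-2\dot\eps x/(x^2-\eps^2)+O(1)$, and so
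$$
\cF=\|\chi\|^2+O(1)=\int_{|x|<1}\frac{4|x|^2}{(|x|^2+\eps^2)^2}+O(1)=8\pi\log\frac1\eps+O(1).
$$

Both $V$ and $w$ are homogeneous in $\dot\eps$, so to find them we may take $|\dot\eps|=b=\eps$. Rescale by $\eps$. Then $e=\eps$, $v^2=\cF b^2$ and $N=0$ in the frame $U=0$, so we have a controlled sequence. The estimate on $f$ shows that $\chi=-\frac12\dot\eps z\phi_Q+o(b)$ in $L^2_{\rm loc}$. In Lemma~\ref{modes} we cannot have $b/\beta\to0$, for then $\chi_\infty=0$ and $\|\chi_\infty\|_4=1$. That lemma therefore gives $V=o(b)$ and $w=\dot\eps+o(b)$ in rescaled units.
\end{proof}

\subsection{The adiabatic limit}

At finite separation we use a compactness argument, in the spirit of \cite{DemStu}.

\begin{proposition}\label{adiabatic}
Suppose that $\eps_a$ is defined on $[0,\bar\sigma]$. Consider states within $d_2$-distance $v_0^2$ of $\cS(v_0,a')$, where $v_0\to0$ and $a'\to a$. Eventually the solutions exist for $0\le v_0t\le\bar\sigma$, and satisfy $N\le Cv_0^2$ in the laboratory frame. Here $C$ depends only on $\eps_0$, an upper bound for $\bar\sigma$ and a lower bound for $\lambda$ along the geodesic. Moreover $u_3$, $\lambda$, $V/v_0$ and $w/v_0$ converge uniformly to their values for the pair $\eps_a(v_0t)$ with velocity $\eps_a'(v_0t)$.
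\end{proposition}

\begin{proof}
We have $v=v_0+O(v_0^2)$ and $N(0)\le Cv_0^2$. Let $2\lambda_*$ be a lower bound for $\lambda$ along the geodesic. Work on the largest initial interval on which $v_0t\le\bar\sigma$, $\lambda\ge\lambda_*$ and $N\le v_0$. By Lemma~\ref{apriori} and Proposition~\ref{LWP}, the solution cannot break down there. As $\|X\|_4^2\le Cv\|\nabla X\|$, the same lemma gives
$$
\|X\|+\|\nabla X\|+\|\dot G\|\le Cv_0,\qquad \|Y\|+\|\nabla Y\|\le C(N+v_0^2).
$$
By (\ref{Hraw}), $|\cH-\frac12N^2|\le Cv_0^2(N+v_0^2)$ and $|\dot\cH|\le Cv_0(N+v_0^2)^2$. Gr\"onwall's inequality yields $N\le Cv_0^2$.

Pass to temporal gauge, so that $\partial_t(u,A)=X$, and to the variable $\sigma=v_0t$. The increment of $(u,A)$ is uniformly Lipschitz in $H^1$, and $\partial_ju$ is bounded in $H^1$. Also $X/v_0$ is bounded in $H^1$ and uniformly Lipschitz in $L^2$, and $Y/v_0^2$ is bounded in $H^1$. Along a subsequence, $(u,A)$ and $X/v_0$ converge in $C^0L^2_{\rm loc}$ to a curve $\Psi$ and its derivative, and $Y/v_0^2$ converges weakly to some ${\sf Y}\in L^\infty H^1$. From (\ref{dirac}),
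\begin{equation}\label{limit}
Y(\Psi)=0,\qquad \cD\Psi'=0,\qquad \nabla_\sigma\Psi'=-\cD^*{\sf Y}.
\end{equation}

Each $\Psi(\sigma)$ solves the vortex equations with $u_3\in H^2$. So it has finitely many cores, and its energy is $2\pi$ times their number. The energy is continuous in $\sigma$, and cores persist under uniformly small perturbations. Hence $\Psi(\sigma)$ is always a single pair. The map $(z_+,z_-)\mapsto u_3\in L^2$ is an injective immersion, so the cores trace a $C^{1,1}$ curve. By the second equation of (\ref{limit}), $\Psi$ is its horizontal lift. By the third, the acceleration of $\Psi$ is orthogonal to $\ker\cD$. The Levi-Civita connection of the quotient metric $g_{L^2}$ is obtained by orthogonal projection onto $\ker\cD$. So the curve is a geodesic, and its initial data identify it as $\eps_a$.

The limit has energy $4\pi$, so no energy is lost. Thus $|\phi|$ and $u_3$ converge in $L^2$ along any convergent sequence of values of $\sigma$. By interpolation, $|\phi|$ converges in $L^4\cap L^6$ and $u_3$ converges uniformly. Together with the weak convergence of $X/v_0$ in $H^1$, this gives the convergence of $\lambda$, $V/v_0$ and $w/v_0$. In particular, the conditions $\lambda\ge\lambda_*$ and $N\le v_0$ eventually hold strictly, and the interval reaches $\bar\sigma$.
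\end{proof}

\subsection{Proof of Theorem~\ref{main}}

The constant in Proposition~\ref{adiabatic} deteriorates near the boundary, so that proposition does not by itself produce a narrow state. We use Proposition~\ref{radiation} to bridge the gap.

Take $\delta$ small enough for Theorem~\ref{collapse}. By Lemma~\ref{small} we can fix $r_1<\eps_0$ such that, for $|\eps|\le r_1$, the following hold:
\begin{itemize}
\item $\lambda/|\eps|$ and $w\eps/\dot\eps$ are within $0.01$ of $1$, and $|V|\le0.01|\dot\eps|$;
\item $\cF\ge4$, and $\cF$ varies by a factor at most $1.01$ on each dyadic interval;
\item $|\eps|\cF\le\frac12\min\{\delta,\delta_1\}$.
\end{itemize}
Put $r_j=2^{1-j}r_1$, $\cF_j=\cF(r_j)$ and $b_j=v_0\cF_j^{-1/2}$. We shall choose a large integer $J$, and afterwards let $v_0\to0$.

Let $\gamma=\arg(-\eps_a'/\eps_a)$. By Clairaut's relation, $|\eps_a|\sqrt\cF\sin\gamma$ is constant. Define the small positive number $a_J$ by
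$$
\eps_0\sqrt{\cF(\eps_0)}\,\sin a_J=r_J\sqrt{\cF_J}\,\sin\tfrac\pi3,
$$
and consider only $|a|\le a_J$. By Lemma~\ref{small}, the minimum of $r\sqrt{\cF(r)}$ on $[r_J,\eps_0]$ is asymptotic to its value at $r_J$. So for large $J$ we have $\cos\gamma\ge0.4$ until $|\eps_a|$ reaches $r_J$. Let $\sigma_j(a)$ be the time at which it reaches $r_j$. This is continuous in $a$. As $J\to\infty$ we have $a_J\to0$ and, by dominated convergence,
\begin{equation}\label{sigmaJ}
\sigma_J(a)=\int_{r_J}^{\eps_0}\frac{\sqrt{\cF(r)}}{\cos\gamma}\,\dd r\to T_*
\end{equation}
uniformly in $a$. For fixed $J$, Proposition~\ref{adiabatic} applies up to $\sigma_J(a)$, uniformly in $a$ by compactness.

Let $\kappa_j=r_jN(\sigma_j/v_0)/b_j^2$, in the laboratory frame. For small $v_0$, Proposition~\ref{adiabatic} bounds $\kappa_1$ by a constant {\em independent of $J$}. On the interval $\sigma_j\le v_0t\le\sigma_{j+1}$, where $j<J$, rescale by $r_j$. For small $v_0$, the rescaled interval has length at most $2/b_j$, and on it $\frac14\le\lambda\le4$, $|V|+|w|\le4b_j$ and
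$$
v(N+ev)=r_j\cF_jb_j^2+O(v_0^3)\le\delta_1b_j^2 .
$$
So Proposition~\ref{radiation} applies, and gives
$$
\kappa_{j+1}\le\frac{\cF_{j+1}}{2\cF_j}\left(\tfrac54\kappa_j+C_1\right)\le\tfrac34\kappa_j+\tfrac35C_1 .
$$
Hence $\kappa_J\le3C_1$ if $J$ is large.

At time $\sigma_J/v_0$, Lemma~\ref{small} shows that $|V|/b_J$ is as small as we please when $J$ is large and $v_0$ is small. So (\ref{reboost}) gives $N_V\le4C_1b_J^2/r_J$. At the same time,
$$
\lambda|w|^2\ge0.9\,b_J^2/r_J,\qquad \max\{|V|,\lambda|w|\}\le1.1\,b_J<v,\qquad v^2\le0.6\,\delta b_J^2/r_J .
$$
The states at this time therefore form a continuous path of $\delta$-narrow states. Their angles are within $0.02$ of $\gamma$, which runs from $-\frac\pi3$ to $\frac\pi3$ as $a$ runs from $-a_J$ to $a_J$. Theorem~\ref{collapse}(ii), applied to a subpath, gives a value of $a$ with property (iii). For a symmetric state near $\cS(v_0,0)$ the same estimates hold and $w$ is real. So $\theta=0$, and Theorem~\ref{collapse}(i) applies.

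In both cases (\ref{accuracy}) gives $0<v_0T-\sigma_J\le2v_0/|w|\le3r_J\sqrt{\cF_J}$. With (\ref{sigmaJ}), this proves (i) for large $J$. Property (ii) follows from Proposition~\ref{adiabatic}, since $\eps_a\to\eps_{\rm rad}$ on $[0,T_*-\alpha]$ as $a\to0$.

Finally, $\cS(v_0,0)$ is also invariant, up to gauge, under $x\mapsto-\bar x$ combined with $u_3\mapsto-u_3$. So $V=0$, and $u_3$ remains odd in $x_1$ and even in $x_2$. A limit in Lemma~\ref{lump} of states with these symmetries is centred at the origin, and has third component $\pm2\ell\,{\rm Re}\,z/(\ell^2+|z|^2)$. It takes the values $(0,0,\pm1)$, with local degree one, at the two points $z=\pm\ell$. The convergence in that lemma is locally uniform, and the rescaled solution is controlled throughout each step of Proposition~\ref{step}. So if $\delta$ was chosen small enough, $u(t)$ takes both values within distance $2\lambda(t)$ of the origin for all $\sigma_J/v_0\le t<T$. \qed

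\end{document}
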